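\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[hidelinks]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\Gm}{{\mathbb G_m}}
\newcommand{\Gmp}[1]{\mathbb G_m^{\wedge #1}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\DM}{\mathcal{DM}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
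\newcommand{\eff}{\mathrm{eff}}
\newcommand{\et}{\text{\'et}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\FSyn}{\mathrm{FSyn}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\upi}{\underline\pi}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\colim}{colim}

\title{Cancellation without transfers and the kernel of $\Gm$-stabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a cancellation theorem for motivic $S^1$-spectra over a field $k$ of characteristic zero. If $E$ is $q$-effective with $q\ge1$, then $\Gm$-stabilization changes no homotopy group of $E$ over any field of cohomological dimension at most $2q$. This bound is sharp. It follows that on a smooth scheme of dimension $d$, a number of $\Gm$-suspensions depending only on $d$ and $\cd(k)$ computes the $\P^1$-stable homotopy groups of every $S^1$-spectrum in all degrees. When $\cd(k)$ is finite, we deduce that $\Gm$-stabilization is conservative on all $1$-effective spectra, including unbounded ones. Finally we show that it fails to be conservative on finite complexes, and we identify its kernel on bounded below spectra with the category of birational spectra whose birational motive vanishes.
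\end{abstract}

\tableofcontents

\section{Introduction}

\subsection*{Motivation}
The passage from motivic spaces to the stable category $\SH(k)$ inverts two circles. By Morel's work \cite{Mor12}, inverting $S^1$ behaves as in topology. What remains is the adjunction
\[ \sigma^\infty\colon \SH^{S^1}(k)\leftrightarrows\SH(k)\colon\omega^\infty \]
which inverts $\Gm$. Bachmann and Yakerson \cite{BY} asked how much information $\sigma^\infty$ loses.

For sheaves with transfers nothing is lost. Voevodsky's cancellation theorem \cite{Voe10} says that tensoring with $\Gm$ is fully faithful on effective motives, and the same holds with framed transfers \cite{AGP}. These theorems concern entire mapping spectra. Without transfers, the known comparisons hold only in a range of degrees. In this article we show that cancellation does hold without transfers, in all degrees, provided that the twist is large compared to the dimension of the source. We then determine the kernel of $\sigma^\infty$ on bounded below spectra.

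From now on $k$ has characteristic zero.

\subsection*{Some recollections about $\Gm$-suspension}
An $S^1$-spectrum is \emph{$q$-effective} if it lies in the localizing subcategory generated by the objects $X_+\wedge\Gmp q$ with $X$ smooth. It was conjectured in \cite{BY} that, for $q\ge1$, stabilization induces an equivalence on the heart of this subcategory. Bachmann proved this for $q\ge2$, and showed that $\sigma^\infty$ is conservative on bounded below $1$-effective spectra \cite{Bac23}. Feld treated $q=2$ in positive characteristic and related the case $q=1$ to a conjecture of Morel \cite{Fel}. These are statements about the lowest homotopy sheaf.

Asok, Bachmann and Hopkins then proved a Freudenthal theorem for $\P^1$-suspension \cite{ABH}. For a connective $q$-effective spectrum $E$ with $q\ge2$, it implies that $E\to\omega^\infty\sigma^\infty E$ is an isomorphism on $\upi_i$ for $i\le q-2$. So the number of $\Gm$-suspensions which it requires grows with the degree $i$.

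\subsection*{Cancellation}
Our main result has no restriction on the degree and no connectivity hypothesis.

\begin{theorem}[See Theorems \ref{thm:fields} and \ref{thm:sharp}]\label{intro:fields}
Let $E\in\SH^{S^1}(k)$ be $q$-effective with $q\ge1$. For every field $K/k$ of cohomological dimension at most $2q$, the map of spectra
\[ E(K)\to(\omega^\infty\sigma^\infty E)(K) \]
is an equivalence. For $k=\C$ and $E=\Gmp q$ this fails for the field $K=\C(t_1,\dots,t_{2q+1})$.
\end{theorem}

\begin{theorem}[Simplified version; see Theorem \ref{thm:cancellation}]\label{intro:cancel}
Suppose that $\cd(k)<\infty$. Let $X$ be a smooth $k$-scheme and let $n\ge\max(1,\cd(k)+\dim X)$. Then for every $E\in\SH^{S^1}(k)$ the map
\[ \map_{\SH^{S^1}(k)}(X_+\wedge\Gmp n,E\wedge\Gmp n)\to\map_{\SH(k)}(\Sigma^\infty X_+,\sigma^\infty E) \]
is an equivalence.
\end{theorem}

For example, over $\C$ a single $\Gm$-suspension computes all $\P^1$-stable homotopy groups on points and curves. The groups $[\Gmp j[i],\Gmp q]$ of maps of $S^1$-spectra over $\C$, with $q\ge1$, agree with the motivic stable stems for all $i$ as soon as $j\le2q$. Over any $k$ of finite cohomological dimension, the localizing subcategory of $\SH(k)$ generated by the varieties of dimension at most $d$ embeds fully faithfully into $\SH^{S^1}(k)$ (Corollary \ref{cor:embedding}). For $q$-effective spaces, $\P^1$-stabilization obeys the full classical Freudenthal range on fields of cohomological dimension at most $2q$ (Corollary \ref{cor:freudenthal}).

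\subsection*{The kernel of $\Gm$-stabilization}
Let $\cK\subset\SH^{S^1}(k)$ be the full subcategory of spectra killed by $\sigma^\infty$. Whether $\cK$ vanishes, with or without a boundedness condition, was left open in \cite[Remark 1.2]{BY}. Recall that a spectrum is \emph{birational} if it inverts dense open immersions, and that the zeroth slice $s_0$ is the localization onto birational spectra.

\begin{theorem}[See Theorems \ref{thm:conservative}, \ref{thm:kernel} and \ref{thm:example}]\label{intro:kernel}${}$
\begin{enumerate}
\item If $\cd(k)<\infty$, then $\sigma^\infty$ is conservative on all $1$-effective spectra, $\cK$ is the kernel of $\Gm\wedge(-)$, and $s_0$ is fully faithful on $\cK$.
\item For any $k$, the functor $s_0$ is an equivalence from the bounded below objects of $\cK$ to the bounded below birational spectra whose birational motive vanishes.
\item For any $k$, there are finite, arbitrarily highly connected motivic spaces $\cX$ such that $\Gm\wedge\cX$ is contractible but no simplicial suspension of $\cX$ is.
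\end{enumerate}
\end{theorem}

We prove nothing in positive characteristic. For unbounded spectra we do not determine the essential image of $s_0|_{\cK}$.

\subsection*{Weights and \'etale descent}
Write $DE$ for the fiber of $E\to\omega^\infty\sigma^\infty E$. The proof of Theorem \ref{intro:fields} has three steps.

First, $D$ takes $q$-effective spectra to $2q$-effective spectra (Section \ref{sec:weight}). For $q\ge2$ we deduce this from \cite{ABH}. For $q=1$ we use a codimension estimate on the stack of finite syntomic schemes. Obtaining effectivity from such an estimate is an idea of Voevodsky \cite{Voe04}. The closest earlier result in weight one is Levine's construction of transfers on the homotopy sheaves of positive slices \cite{Lev10}.

Second, every $w$-effective $S^1$-spectrum with $w\ge1$ satisfies \'etale descent on fields of cohomological dimension at most $w$ (Section \ref{sec:etale}). This rests on the norm residue theorem and on Levine's convergence theorem for the slice tower \cite{Lev13}. For motivic cohomology the phenomenon goes back to Suslin \cite{Sus}. Related comparisons for $\P^1$-spectra are proved in \cite{Lev14,BEO}.

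Third, $DE$ vanishes on algebraically closed fields, because cancellation holds \'etale locally (Section \ref{sec:cancel}). By the first two steps it then vanishes in cohomological dimension at most $2q$. Section \ref{sec:kernel} studies the kernel by iterating $D$.

\subsection*{Use of $\infty$-categories}
All categories of sheaves and spectra are $\infty$-categories, and limits, colimits and commutative monoids are meant in that sense. We write $\map$ for mapping spectra and $[1]$ for the simplicial shift.

\subsection*{Notation and conventions}
We abbreviate $\cS=\SH^{S^1}(k)$. This is the category of $\A^1$-invariant Nisnevich sheaves of spectra on $\Sm_k$. A pointed sheaf of spaces and its image in $\cS$ are usually denoted by the same symbol, and $T=\A^1/\Gm$.

We write $\cS(q)\subset\cS$ and $\SH(k)^\eff(q)\subset\SH(k)$ for the subcategories of $q$-effective objects, and $f_q$ for the $q$-effective cover. Connectivity refers to the homotopy $t$-structure.

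For a field $K/k$, the spectrum $E(K)$ is the colimit of the $E(\Spec R)$ over smooth $k$-subalgebras $R\subset K$. The number $\cd(K)$ is the Galois cohomological dimension of $K$ for torsion coefficients. We use the inequality $\cd(K)\le\cd(k)+\operatorname{trdeg}(K/k)$ without comment.

\section{The weight of the stabilization map}\label{sec:weight}

\subsection{Generalities}
Put
\[ Q=\omega^\infty\sigma^\infty\simeq\colim_n\Omega_\Gm^n\Sigma_\Gm^n,\qquad D=\fib(\mathrm{id}\to Q). \]
These are colimit preserving endofunctors of $\cS$. We use the following known facts.
\begin{enumerate}
\item[(F1)] The functor $\omega^\infty$ preserves colimits, is conservative on $\SH(k)^\eff$, and maps $\SH(k)^\eff(q)$ into $\cS(q)$ \cite[Lemma 6.1]{BY}. Moreover $\Omega_\Gm\cS(q+1)\subset\cS(q)$ \cite[Theorem 7.4.2]{Lev08}.
\item[(F2)] The functors $\Omega_\Gm$, $Q$, $f_q$ and $s_0$ preserve connective objects. The category $\cS(q)\cap\cS_{\ge0}$ is generated under colimits and extensions by the objects $X_+\wedge\Gmp q$ \cite[Lemma 6.2]{BY}.
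\item[(F3)] For $E\in\cS$ and $X$ smooth and connected, the map $\upi_iE(X)\to\upi_iE(k(X))$ is injective \cite[Lemma 6.4.4]{Mor05}.
\item[(F4)] Base change $E\mapsto E_K$ along a field extension commutes with colimits, $\Sigma_\Gm$ and $\Omega_\Gm$, and $E_K(\Spec K)\simeq E(K)$ \cite[Appendix A]{Hoy}. In particular it commutes with $D$ and preserves $q$-effective objects.
\end{enumerate}

The goal of this section is the following estimate.

\begin{theorem}\label{thm:doubling}
Let $q\ge1$ and $E\in\cS(q)$. Then $DE\in\cS(2q)$. If $q\ge2$ and $E$ is $m$-connective, then $DE$ is $(m+q-1)$-connective.
\end{theorem}

\subsection{Weight one}
Let $V$ be a smooth affine scheme. Write $\FSyn(V)$ for the stack whose sections over $U$ are the finite syntomic $U$-schemes $Z$ together with a morphism $Z\to V$. It is a commutative monoid under disjoint union, and its degree one part is $V$.

For a Nisnevich sheaf of commutative monoids $M$, let
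\[ B^\infty M=\colim_n\,(\Sigma^\infty_{S^1}B^nM)[-n]\in\cS \]
be the motivic localization of its Segal spectrum. The functor $B^\infty$ preserves colimits. By \cite[\S4.1]{EHKSY}, very effective $\MGL$-modules are equivalent to grouplike motivic spaces with finite syntomic transfers, compatibly with the free functors. Applied to free modules, this gives an equivalence
\begin{equation}\label{eq:recognition}
B^\infty\FSyn(V)\simeq\omega^\infty(\MGL\wedge\Sigma^\infty V_+),
\end{equation}
natural in $V$ and compatible with the maps from $V_+$.

Fix a smooth affine $X$. Put $V=X\times\A^1$, $V_0=X\times\Gm$, $P=\FSyn(V)$ and $P_0=\FSyn(V_0)$. A section of $P$ is a triple $(Z,\,Z\to X,\,g\in\mathcal O(Z))$, and $P_0\subset P$ is the open substack on which $g$ is invertible. Disjoint union defines a morphism
\[ e\colon V\times P_0\to P. \]
It is representable and \'etale. Indeed, to split off a summand of degree one from $Z\to U$ is to give a section through the \'etale locus of $Z\to U$, and it is an open condition that the other summand lie in $P_0$.

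Let $P_1\subset P$ be the union of $P_0$ and the image of $e$. This is an open substack, stable under the action of $P_0$. A geometric point lies in $P_1\setminus P_0$ exactly when $g$ vanishes at a single point of $Z$ and $Z$ is reduced at that point.

\begin{lemma}\label{lem:syntomic}${}$
\begin{enumerate}
\item We have $P/P_1\in\cS(2)$.
\item The following is a pushout square of Nisnevich sheaves with $P_0$-action:
\[ \begin{CD} V_0\times P_0@>>>V\times P_0\\ @VVV @VVeV\\ P_0@>>>P_1. \end{CD} \]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Finite local complete intersections have unobstructed deformations and can be smoothed. Hence the stack of finite syntomic schemes of degree $d$ is smooth, and the \'etale schemes form a dense open substack. Since $X$ is smooth, the same is true of the degree $d$ part of $\FSyn(X)$.

The map $P\to\FSyn(X)$ is a vector bundle, with fiber $\mathcal O(Z)$ over a geometric point $Z$. If $Z$ is reduced, then $P\setminus P_1$ meets this fiber in the set of functions with at least two zeros, which has codimension at least $2$. If $Z$ is not reduced, then $P\setminus P_1$ meets the fiber in a subset of the non-units, which has codimension at least $1$. The non-reduced $Z$ have codimension at least $1$ in $\FSyn(X)$. So $P\setminus P_1$ has codimension at least $2$ in $P$.

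Choosing a basis of $\mathcal O_Z$ presents the degree $d$ part of $P$ as $H/\mathrm{GL}_d$, with $H$ a smooth scheme. Since $\mathrm{GL}_d$-torsors are Zariski locally trivial, this is also the quotient in Nisnevich sheaves. Let $H_1\subset H$ be the preimage of $P_1$. Stratifying $H\setminus H_1$ by smooth subschemes with trivial normal bundles and applying homotopy purity, we get $H/H_1\in\cS(2)$. Finally, $P/P_1$ is the sum over $d$ of the geometric realizations of the objects $H/H_1\wedge(\mathrm{GL}_d^\bullet)_+$.

(2) The square is cartesian and $e$ is \'etale. A geometric point of $P_1\setminus P_0$ has exactly one preimage under $e$, obtained by splitting off the zero of $g$. Thus $e$ is an isomorphism over the reduced complement of $P_0$. So the square becomes a Nisnevich distinguished square after pullback to any smooth scheme over $P_1$. Colimits of sheaves are universal, and the claim follows. All the maps are equivariant if $P_0$ acts on the products through the second factor.
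\end{proof}

\begin{proposition}\label{prop:weight-one}
We have $D(\cS(1))\subset\cS(2)$.
\end{proposition}
\begin{proof}
It is enough to treat $E=V/V_0=X_+\wedge T$. Call a map in $\cS$ a \emph{$2$-equivalence} if its cofiber lies in $\cS(2)$. Let
\[ W=|P\times P_0^\bullet|,\qquad W_1=|P_1\times P_0^\bullet| \]
be the homotopy orbits of $P_0$ acting on $P$ and on $P_1$. Taking orbits in Lemma \ref{lem:syntomic}(2) gives $W_1\simeq V/V_0$. Since $\cS(2)$ is a tensor ideal, Lemma \ref{lem:syntomic}(1) shows that $E\simeq W_1\to W$ is a $2$-equivalence. In particular $W\in\cS(1)$, and so $W^{\wedge j}\in\cS(2)$ for $j\ge2$.

Now $W$ is the cofiber of $P_0\to P$ in commutative monoids. For a finite pointed set $I$, the cofiber in $\cS$ of the map $I\wedge W\to\prod_{I\setminus *}W$ is a sum of objects $W^{\wedge j}$ with $j\ge2$. Letting $I$ run through the terms of a simplicial model of $S^n$, we see that $W[n]\to B^nW$ is a $2$-equivalence. Hence so is $W\to B^\infty W$.

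By \eqref{eq:recognition} we have $B^\infty W\simeq\omega^\infty(\MGL\wedge\sigma^\infty E)$. We have therefore shown that the composite
\[ E\to QE\to\omega^\infty(\MGL\wedge\sigma^\infty E) \]
is a $2$-equivalence. The cofiber of the unit of $\MGL$ is $1$-effective \cite[\S3]{Spi}, so the second map is a $2$-equivalence by (F1). Hence so is the first.
\end{proof}

\subsection{Higher weights}
We recall the theorem of Asok, Bachmann and Hopkins \cite[Theorem 1]{ABH}. Let $O(S^{p,q})$ be the class of pointed motivic spaces generated under colimits and cofiber extensions by the $S^{p-q}\wedge\Gmp q\wedge X_+$. If $\cX\in O(S^{p,q})$ with $q\ge2$ and $p-q\ge2$, then the fiber of $\cX\to\Omega_{\P^1}\Sigma_{\P^1}\cX$ lies in $O(S^{a,2q})$, where $a=\min(2p-1,p+2q-1)$.

\begin{proof}[Proof of Theorem \ref{thm:doubling}]
By Proposition \ref{prop:weight-one} we may assume that $q\ge2$. By (F2) we may assume that $E$ is the suspension spectrum of $\cX=X_+\wedge\Gmp q$ and that $m=0$.

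Let $\mathcal F_j$ be the fiber of $\Sigma^j\cX\to\Omega_{\P^1}\Sigma_{\P^1}\Sigma^j\cX$, where $\Sigma$ is the simplicial suspension. For $j\ge q$ the theorem just quoted gives $\mathcal F_j\in O(S^{j+3q-1,2q})$. Hence $(\Sigma^\infty_{S^1}\mathcal F_j)[-j]$ is $2q$-effective and $(q-1)$-connective.

The $\mathcal F_j$ form an $S^1$-prespectrum. Passing from a prespectrum to the associated spectrum is a filtered colimit of loop functors, so it commutes with fibers and with $\Omega_{\P^1}$. Thus
\[ \fib(E\to\Omega_\Gm\Sigma_\Gm E)\simeq\colim_j\,(\Sigma^\infty_{S^1}\mathcal F_j)[-j] \]
is $2q$-effective and $(q-1)$-connective.

Apply this to $\Sigma_\Gm^nE$ and use (F1) and (F2). We find that the fiber of $\Omega_\Gm^n\Sigma_\Gm^nE\to\Omega_\Gm^{n+1}\Sigma_\Gm^{n+1}E$ is $(2q+n)$-effective and $(q+n-1)$-connective. Taking the colimit over $n$ proves the theorem.
\end{proof}

\begin{corollary}\label{cor:iterate}
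Let $E\in\cS(1)$ and $n\ge1$. Then $D^nE\in\cS(2^n)$. If $E$ is $m$-connective, then $D^nE$ is $(m+n-2)$-connective.
\end{corollary}
\begin{proof}
By (F2) the first application of $D$ lowers the connectivity by at most one. By Theorem \ref{thm:doubling} each further application raises it by at least one, and every application doubles the effectivity.
\end{proof}

\section{\'Etale descent in high weight}\label{sec:etale}

In this section we assume that $c=\cd(k)$ is finite. Write $F_\et$ for the \'etale hypersheafification of a presheaf of spectra $F$ on $\Sm_k$. For $X\in\Sm_k$, the \'etale $X$-schemes have uniformly bounded \'etale cohomological dimension. Consequently $F\mapsto F_\et(X)$ preserves sums and is computed by a descent spectral sequence with finitely many columns; see \cite[\S2]{Bac21}.

\begin{theorem}\label{thm:descent}
Let $w\ge1$ and $F\in\cS(w)$.
\begin{enumerate}
\item The sheaf $F_\et$ is $\A^1$-invariant.
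\item If $X$ is smooth and $c+\dim X\le w$, then $F(X)\to F_\et(X)$ is an equivalence.
\end{enumerate}
\end{theorem}

\subsection{The case of motives}

\begin{lemma}\label{lem:motives}
Theorem \ref{thm:descent} holds for $F=\omega^\infty(H\Z\wedge Y_+\wedge T^{\wedge w})$ with $Y$ smooth and projective.
\end{lemma}
\begin{proof}
We may assume that $Y$ is connected. Put $n=w+\dim Y$. By Poincar\'e duality,
\[ F(U)\simeq R\Gamma_{\mathrm{Zar}}(U\times Y,\Z(n))[2n]. \]
Define $F'(U)=R\Gamma_\et(U\times Y,\Z(n))[2n]$, and let $G$ be the cofiber of $F\to F'$. These are complexes of presheaves with transfers.

Rationally $F$ and $F'$ agree. Modulo a prime $\ell$, the presheaf $F'$ is \'etale cohomology with coefficients in $\mu_\ell^{\otimes n}$. So $F'$ is an $\A^1$-invariant \'etale hypersheaf and $G\otimes\Q=0$.

Let $\epsilon$ be the map from the \'etale site to the Zariski site. The norm residue theorem gives $\Z/\ell(n)\simeq\tau^{\le n}R\epsilon_*\mu_\ell^{\otimes n}$ \cite[\S6]{Voe11}. By \cite{BO}, the sheaves $R^j\epsilon_*\mu_\ell^{\otimes n}$ vanish on a smooth variety whose function field has cohomological dimension less than $j$. Hence $(G/\ell)(X)=0$ whenever $c+\dim X\le w$. Since this holds for all $\ell$, we get $G(X)=0$ for such $X$.

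The same argument over $\bar k$ gives $(G/\ell)(\bar k)=0$. The homotopy presheaves of $G/\ell$ are torsion, homotopy invariant and have transfers. By Suslin rigidity \cite[Theorem 7.20]{MVW} their \'etale sheafifications are pulled back from $\Spec k$, and so they vanish. Thus $G_\et=0$, which means that $F_\et\simeq F'$. Both assertions follow.
\end{proof}

\subsection{D\'evissage}

\begin{definition}\label{def:local}
Let $\Phi$ be a colimit preserving functor from $\cS$ to spectra. We call $\Phi$ \emph{local} if there is an integer $d\ge1$ with the following property. For every $i$, a composite of $d$ maps in $\cS$ induces zero on $\pi_i\Phi$, provided that each of the maps induces zero on $\upi_t(-)(K)$ for all $|t-i|\le d$ and all finitely generated $K/k$ of transcendence degree at most $d$.
\end{definition}

Applying the condition to identity maps, we see that a local functor lowers connectivity by at most $d$.

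\begin{lemma}\label{lem:local}
The functors $F\mapsto F(X)$ and $F\mapsto F_\et(X)$ are local for every smooth $X$. The cofiber of a natural transformation between local functors is local.
\end{lemma}
\begin{proof}
Let $r$ bound the cohomological dimension of $X$ in the topology under consideration. The descent spectral sequence gives a natural filtration on $\pi_i$ of the spectrum of sections. Its layers are subquotients of the groups $H^s(X,\upi_{i+s}F)$ with $0\le s\le r$.

Take $d>r+\dim X$. By (F3), a map as in Definition \ref{def:local} is zero on the restrictions of the sheaves $\upi_{i+s}$ to the small site of $X$. It therefore raises the filtration, and a composite of $d$ such maps is zero.

For the cofiber of local functors with constants $d$ and $d'$, the long exact sequence of homotopy groups shows that the constant $d+d'+1$ works.
\end{proof}

We shall use Levine's convergence theorem \cite[Theorem 4]{Lev13} in the following form. Let $N\in\SH(k)$ be compact and fix $t$ and $d$. Then for $n\gg0$ the map $\upi_t(\omega^\infty f_nN)(K)\to\upi_t(\omega^\infty N)(K)$ is zero for all $K/k$ of transcendence degree at most $d$. The theorem is stated for the thick subcategory generated by twists of smooth projective varieties. In characteristic zero this contains all compact objects.

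\begin{proposition}\label{prop:devissage}
Let $\Phi$ be local and $w\ge1$. If $\Phi$ vanishes on $\omega^\infty(H\Z\wedge Y_+\wedge T^{\wedge w})$ for all smooth projective $Y$, then it vanishes on $\cS(w)$.
\end{proposition}
\begin{proof}
Put $\Psi=\Phi\omega^\infty$. We first show that $\Psi$ vanishes on $\SH(k)^\eff(w)$.

By resolution of singularities, the objects $Y_+\wedge T^{\wedge w}$ generate this category. So $\Psi(H\Z\wedge N)=0$ for every $w$-effective $N$. The fiber $\bar H$ of the unit of $H\Z$ is $1$-effective \cite{Voe04}. It follows by induction on $n$ that
\begin{equation}\label{eq:adams}
\Psi(\bar H^{\wedge n}\wedge N)\xrightarrow{\ \simeq\ }\Psi(N).
\end{equation}

Let $N$ be compact and $w$-effective, let $x\in\pi_i\Psi(N)$, and let $d$ be as in Definition \ref{def:local}. By Levine's theorem we can choose $n\ge w$ such that $\omega^\infty f_nN\to\omega^\infty N$ has the vanishing property in that definition.

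The spectrum $\bar H^{\wedge n}\wedge N$ is $n$-effective, so it is a filtered colimit of compact $n$-effective spectra. By \eqref{eq:adams}, $x$ lifts to $\pi_i\Psi(N_1)$ for one of them, say $N_1$. The map $N_1\to N$ factors through $f_nN$, so it too has the vanishing property after applying $\omega^\infty$.

Since $N_1$ is again compact and $w$-effective, we can repeat the construction. We obtain $N_d\to\dots\to N_1\to N$ together with a lift of $x$ to $\pi_i\Psi(N_d)$. Hence $x=0$. Thus $\Psi$ vanishes on compact $w$-effective spectra, and so on all $w$-effective spectra.

Now let $F\in\cS(w)$ be connective. Each $D^nF$ is $w$-effective, so $\Phi(QD^nF)=0$. The fiber sequences $D^{n+1}F\to D^nF\to QD^nF$ show that $\Phi(F)\simeq\Phi(D^nF)$ for all $n$. By Corollary \ref{cor:iterate}, the connectivity of the right hand side tends to infinity. So $\Phi(F)=0$. Connective objects generate $\cS(w)$ as a localizing subcategory, and we are done.
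\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:descent}]
Apply Proposition \ref{prop:devissage} to the cofibers of $F_\et(X)\to F_\et(X\times\A^1)$ and of $F(X)\to F_\et(X)$. These functors are local by Lemma \ref{lem:local}, and they satisfy the hypothesis by Lemma \ref{lem:motives}.
\end{proof}

\section{Cancellation}\label{sec:cancel}

\subsection{Vanishing on fields}
Let $L_\et$ be the localization of $\cS$ onto the subcategory of \'etale hypersheaves.

\begin{lemma}\label{lem:etale-cancel}
Suppose that $k$ is algebraically closed. Then $L_\et E\to\Omega_\Gm^nL_\et\Sigma_\Gm^nE$ is an equivalence for all $E\in\cS$ and $n\ge0$.
\end{lemma}
\begin{proof}
\'Etale hypersheaves are closed under sums, so both sides preserve colimits. We may therefore check the claim rationally and modulo each prime $\ell$.

With rational coefficients, $\A^1$-invariant \'etale hypersheaves form the category of effective \'etale motives without transfers. By Ayoub's theorem \cite[Th\'eor\`eme B.1]{Ayo}, adding transfers is a symmetric monoidal equivalence from this category to $\DM^\eff(k,\Q)$. So the claim is Voevodsky's cancellation theorem \cite{Voe10}.

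After $\ell$-completion, $\Gm$-stabilization of $\A^1$-invariant \'etale hypersheaves of spectra is an equivalence, by the rigidity theorem of Bachmann and Hoyois \cite[Theorem 3.1]{BH}. Hence $\Gm$ is invertible in the $\ell$-complete category, which gives the claim for $E/\ell$.
\end{proof}

\begin{theorem}\label{thm:fields}
Let $q\ge1$ and $E\in\cS(q)$. Then $DE(K)=0$ for every field $K/k$ with $\cd(K)\le2q$.
\end{theorem}
\begin{proof}
By (F4) we may assume that $K=k$.

Suppose first that $k$ is algebraically closed. By Theorem \ref{thm:descent}(1) we have $L_\et F\simeq F_\et$ for every $1$-effective $F$. Consider the commutative square
\[ \begin{CD}
E(k)@>>>(\Omega_\Gm^n\Sigma_\Gm^nE)(k)\\
@VVV @VVV\\
(L_\et E)(k)@>>>(\Omega_\Gm^nL_\et\Sigma_\Gm^nE)(k).
\end{CD} \]
The left map is an equivalence because $k$ is algebraically closed. The bottom map is an equivalence by Lemma \ref{lem:etale-cancel}. The right map is a retract of
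\[ (\Sigma_\Gm^nE)(\mathbb G_m^{\times n})\to(\Sigma_\Gm^nE)_\et(\mathbb G_m^{\times n}). \]
This is an equivalence by Theorem \ref{thm:descent}(2), since $\Sigma_\Gm^nE\in\cS(n+1)$. So the top map is an equivalence. Passing to the colimit over $n$ gives $DE(k)=0$.

Now let $k$ be any field with $\cd(k)\le2q$. By Theorem \ref{thm:doubling} the spectrum $DE$ is $2q$-effective. So $DE(k)\simeq(DE)_\et(k)$ by Theorem \ref{thm:descent}(2). The restriction of $(DE)_\et$ to the small \'etale site of $k$ is a hypersheaf whose only stalk is $DE(\bar k)$. This stalk vanishes by the first case.
\end{proof}

\begin{corollary}\label{cor:schemes}
Let $q\ge1$ and $E\in\cS(q)$. If $X$ is smooth and $\cd(k)+\dim X\le2q$, then $DE(X)=0$.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:fields} and (F3), the homotopy sheaves of $DE$ vanish on the small Nisnevich site of $X$. This site has finite cohomological dimension.
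\end{proof}

\subsection{Applications}

\begin{theorem}\label{thm:cancellation}
Let $q,n\ge0$, let $E\in\cS(q)$ and let $X$ be smooth. If $n+q\ge1$ and $n+2q\ge\cd(k)+\dim X$, then
\[ \map(X_+\wedge\Gmp n,E\wedge\Gmp n)\to\map(\Sigma^\infty X_+,\sigma^\infty E) \]
is an equivalence.
\end{theorem}
\begin{proof}
The fiber of this map is a summand of $(D\Sigma_\Gm^nE)(X\times\mathbb G_m^{\times n})$. The spectrum $\Sigma_\Gm^nE$ is $(n+q)$-effective, and $\cd(k)+\dim X+n\le2(n+q)$. So Corollary \ref{cor:schemes} applies.
\end{proof}

\begin{corollary}\label{cor:embedding}
Suppose that $\cd(k)<\infty$.
\begin{enumerate}
\item Let $n\ge\max(1,\cd(k)+d)$. The functor $\Sigma_\Gm^{-n}\sigma^\infty$ is an equivalence from the localizing subcategory of $\cS$ generated by the $X_+\wedge\Gmp n$ with $\dim X\le d$ to the localizing subcategory of $\SH(k)$ generated by the $\Sigma^\infty X_+$ with $\dim X\le d$.
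\item The functor $\sigma^\infty$ induces an equivalence $\bigcap_q\cS(q)\simeq\bigcap_q\SH(k)^\eff(q)$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) The functor preserves colimits and matches the two sets of compact generators. By Theorem \ref{thm:cancellation} it induces equivalences on the mapping spectra between them.

(2) By (F1) the adjunction restricts to these subcategories, and the right adjoint is conservative. The unit is an equivalence by Corollary \ref{cor:schemes}.
\end{proof}

\begin{corollary}\label{cor:freudenthal}
Let $\cX$ be an $(m-1)$-connected pointed motivic space with $m\ge2$, whose image in $\cS$ is $q$-effective with $q\ge1$. Let $\cd(K)\le2q$. Then
\[ \upi_i(\cX)(K)\to\upi_i(\Omega^\infty_{\P^1}\Sigma^\infty_{\P^1}\cX)(K) \]
is bijective for $i\le2m-2$ and surjective for $i=2m-1$.
\end{corollary}
\begin{proof}
Combine Morel's simplicial suspension theorem \cite[Theorem 6.61]{Mor12} with Theorem \ref{thm:fields}.
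\end{proof}

\subsection{Optimality of the bound}

\begin{theorem}\label{thm:sharp}
Let $k=\C$ and $q\ge1$. The map
\[ \map_{\cS}(\Gmp j,\Gmp q)\to\map_{\SH(\C)}(\Sigma^\infty\Gmp j,\Sigma^\infty\Gmp q) \]
is an equivalence for $j\le2q$, but not for $j=2q+1$. In particular $D(\Gmp q)$ does not vanish on $\C(t_1,\dots,t_{2q+1})$.
\end{theorem}
\begin{proof}
The case $j\le2q$ follows from Corollary \ref{cor:schemes}. The last assertion follows from the case $j=2q+1$: if $D(\Gmp q)$ vanished on that field, then by (F3) and Theorem \ref{thm:fields} its homotopy sheaves would vanish at every point of $\mathbb G_m^{\times(2q+1)}$, and the coniveau filtration would force its sections over this scheme to vanish. More directly, $\Omega_\Gm^{2q+1}D(\Gmp q)(\C)$ has homotopy groups $(\upi_iD(\Gmp q))_{-2q-1}(\C)$, since $\Omega_\Gm$ acts on homotopy sheaves by contraction, and by (F3) these inject into $\upi_iD(\Gmp q)(\C(t_1,\dots,t_{2q+1}))$.

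Suppose then that the map is an equivalence for $j=2q+1$. Together with Corollary \ref{cor:schemes}, this shows that $\sigma^\infty$ induces an equivalence on $\map(T^{\wedge j},E)$ whenever $j\le2q+1$ and $E$ is built from finitely many shifts of spheres $T^{\wedge i}$ with $i\ge q$. The spectrum
\[ N=T^{-1}\wedge\Sigma^\infty(\P^{2q+2}/\P^q) \]
has one cell $T^{\wedge j}$ for each $q\le j\le2q+1$. Lifting the attaching maps one at a time, we find a finite $E\in\cS$ with $\sigma^\infty E\simeq N$. Choose $m\ge2$ such that $E[m]$ is the suspension spectrum of a finite pointed colimit $\cY$ of smooth schemes.

Let $h$ be the hyperplane class, and let $x\in H^{2q,q}(N;\Z/2)$ correspond to $h^{q+1}$. The Betti realization $\bar x$ of $x$ satisfies $\Sq^{2q+2}\bar x\ne0$, because $\Sq^{2q+2}h^{q+1}=h^{2q+2}$. On the other hand
\begin{equation}\label{eq:vanish}
H^{4q+2,2q}(N;\Z/2)=0,
\end{equation}
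since the cells contribute only groups $H^{2b+2,b}(\C;\Z/2)$, and these are zero. We reach a contradiction by showing that $\Sq^{2q+2}\bar x$ lifts to the group \eqref{eq:vanish}.

Let $\Lambda$ be the Nisnevich sheaf of $\mathcal E_\infty$-algebras $U\mapsto C^*(U(\C);\F_2)$, and let $\Lambda_j$ be its $(-j)$-connective cover. By the norm residue theorem and Artin's comparison theorem, $\Lambda_j\to\Lambda$ is the realization map $\Z/2(j)\to\Lambda$. The sheaf $(\Lambda_q^{\otimes2})_{hC_2}$ is $(-2q)$-connective, so the multiplication of $\Lambda$ induces a map $(\Lambda_q^{\otimes2})_{hC_2}\to\Lambda_{2q}$.

Taking sections over $\cY$, we obtain a map $(\Lambda_q(\cY)^{\otimes2})_{hC_2}\to\Lambda_{2q}(\cY)$ which lifts the extended square map of $C^*(\cY(\C);\F_2)$. The Steenrod squares of a class are the images of certain elements of its extended square. So on $\cY$ every Steenrod square of a class of weight $q$ lifts to weight $2q$.

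The reduced cohomology of $\cY$ with coefficients in $\Lambda_j$ is $H^{*,j}(N;\Z/2)$ shifted by $m$, and Steenrod squares commute with suspension. Hence $\Sq^{2q+2}\bar x$ lifts to \eqref{eq:vanish}, which is the desired contradiction.
\end{proof}

\begin{remark}
Taking $X=\mathbb G_m^{\times(n+1)}$ and $E=S^0$ over $\C$, we see that the bound $n\ge\cd(k)+\dim X$ in Theorem \ref{intro:cancel} cannot be lowered by one. Moreover $\sigma^\infty$ is not fully faithful on $\cS(q)$ for any $q\ge1$. So the equivalence of hearts conjectured in \cite{BY} does not extend to the stable categories.
\end{remark}

\section{The kernel of $\Gm$-stabilization}\label{sec:kernel}

\subsection{Conservativity in positive weight}
Recall that $\cK$ denotes the kernel of $\sigma^\infty$. Let us call $E\in\cS$ \emph{admissible} if $E$ is bounded below or $\cd(k)<\infty$. By (F2), the functors $f_1$ and $\Sigma_\Gm$ preserve admissible objects.

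\begin{lemma}\label{lem:complete}
Let $F\in\cS(1)$ be admissible. Then $\lim_nD^nF=0$, and $\map(E,F)=0$ for all $E\in\cK$.
\end{lemma}
\begin{proof}
If $F$ is bounded below, then the connectivity of $D^nF$ tends to infinity by Corollary \ref{cor:iterate}. If $\cd(k)<\infty$, then $D^nF(X)=0$ as soon as $n\ge1$ and $2^n\ge\cd(k)+\dim X$, by Corollaries \ref{cor:iterate} and \ref{cor:schemes}. In both cases the limit vanishes.

The cofiber of $D^{n+1}F\to D^nF$ lies in the image of $\omega^\infty$, so it receives no maps from $\cK$. Hence $\map(E,F)\simeq\map(E,\lim_nD^nF)=0$.
\end{proof}

For bounded below spectra, part (1) of the next theorem is due to Bachmann \cite{Bac23}.

\begin{theorem}\label{thm:conservative}
Let $E,E'\in\cS$ be admissible.
\begin{enumerate}
\item If $E\in\cK\cap\cS(1)$, then $E=0$.
\item We have $E\in\cK$ if and only if $\Gm\wedge E=0$.
\item If $E,E'\in\cK$, then $\map(E,E')\to\map(s_0E,s_0E')$ is an equivalence.
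\end{enumerate}
\end{theorem}
\begin{proof}
For (1), apply Lemma \ref{lem:complete} with $F=E$. For (2), apply (1) to $\Gm\wedge E$; the converse is clear. For (3), note that $\map(s_0E,s_0E')\simeq\map(E,s_0E')$. So the fiber of the map in question is $\map(E,f_1E')$, which vanishes by Lemma \ref{lem:complete}.
\end{proof}

\subsection{The birational description}
The \emph{birational motive} of $F\in\cS$ is the image of its motive in the quotient $\DM^\eff(k)/\DM^\eff(k)(1)$; see \cite{KS}.

\begin{lemma}\label{lem:birational}
The birational motive of $F$ vanishes if and only if $\sigma^\infty F$ is $1$-effective.
\end{lemma}
\begin{proof}
Since $\bar H$ is $1$-effective, $\sigma^\infty F$ is $1$-effective if and only if $H\Z\wedge\sigma^\infty F$ is. The latter is the underlying spectrum of the motive of $F$ \cite{RO}. The forgetful functor from effective motives to effective spectra is conservative. It preserves $1$-effective objects, and by adjunction it preserves their right orthogonal. So it detects $1$-effectivity.
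\end{proof}

\begin{theorem}\label{thm:kernel}
The functor $s_0$ induces an equivalence between the bounded below objects of $\cK$ and the bounded below birational spectra with vanishing birational motive.
\end{theorem}
\begin{proof}
If $E\in\cK$, then $\sigma^\infty s_0E\simeq\sigma^\infty f_1E[1]$ is $1$-effective. So the functor is well defined by (F2) and Lemma \ref{lem:birational}. It is fully faithful by Theorem \ref{thm:conservative}(3).

It remains to prove essential surjectivity. Let $F$ be birational and bounded below, with $\sigma^\infty F$ being $1$-effective. We show that
\[ E=\lim_nD^nF \]
lies in $\cK$ and satisfies $s_0E\simeq F$.

For any $G\in\cS$, the spectra $QDG$ and $DQG$ are the fibers of the two unit maps $QG\to QQG$. Both maps are sections of the multiplication $QQG\to QG$, so $QDG\simeq DQG$. By induction,
\[ QD^nF\simeq D^nQF. \]
Now $QF$ is bounded below and $1$-effective, by (F1) and (F2). By Corollary \ref{cor:iterate}, $QD^nF$ is therefore $1$-effective and $m_n$-connective, for some increasing sequence $m_n\to\infty$.

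The spectra $QD^nF$ are the cofibers of the maps $D^{n+1}F\to D^nF$. This has two consequences. First, $s_0D^nF\simeq s_0F\simeq F$ for all $n$. Second, the cofiber of $E\to D^nF$ is $m_n$-connective. For the latter we use that smooth schemes have finite Nisnevich cohomological dimension, so that the homotopy sheaves of $E$ are the eventual values of those of the tower. In particular $E$ is bounded below.

By (F2), the cofiber of $s_0E\to s_0D^nF\simeq F$ is $m_n$-connective for every $n$. Hence $s_0E\simeq F$.

Similarly, the map $QE\to QD^nF$ has $m_n$-connective target and $m_n$-connective cofiber. So $QE$ is $(m_n-1)$-connective for every $n$, and thus $QE=0$. By (F1) we conclude that $\sigma^\infty E=0$.
\end{proof}

\subsection{A finite complex in the kernel}

\begin{theorem}\label{thm:example}
For every $m\ge2$ there is a finite $(m-1)$-connected pointed motivic space $\cX$ over $k$ such that $\Gm\wedge\cX\simeq*$ and $\Sigma^\infty_{S^1}\cX\ne0$.
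\end{theorem}
\begin{proof}
Let $A$ be an elliptic curve over $\Q$, and let $C$ be the cofiber of multiplication by $3$ on $A$. Put
\[ \cY=C\wedge(S^m\cup_2e^{m+1}),\qquad\cX_0=\Spec\Q(i)_+\wedge\cY. \]
Let $\cX$ be the base change of $\cX_0$ to $k$. It is finite, and it is $(m-1)$-connected by Morel's connectivity theorem \cite[Theorem 6.38]{Mor12}.

The motive of $A$ has homotopy sheaves $\Z\oplus A$ in degree $0$ and $\Gm$ in degree $1$. Multiplication by $3$ acts on $\Z$, $A$ and $\Gm$ by $1$, $3$ and $9$ respectively. So it is an equivalence modulo $2$, and the motive of $\cY$ vanishes.

Over a field of characteristic zero and finite $2$-cohomological dimension, a compact motivic spectrum with vanishing motive is zero \cite{Bac18}. Thus $\Sigma^\infty\cY$ vanishes over $\Q(i)$. It follows that $\Sigma^\infty\cX_0=0$, and hence $\Sigma^\infty\cX=0$. By Theorem \ref{thm:conservative}(2), $\Sigma^\infty_{S^1}(\Gm\wedge\cX)=0$. The space $\Gm\wedge\cX$ is simply connected, so it is contractible by Morel's suspension theorem \cite[Theorem 6.61]{Mor12}.

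To see that $\Sigma^\infty_{S^1}\cX\ne0$, we may assume that $i\in k$. Then $\cY$ is a wedge summand of $\cX$. Define a presheaf $M$ on connected smooth schemes by
\[ M(U)=\F_2[A(U)]/\F_2[3A(U)], \]
where $\F_2[-]$ is the free vector space on a set, and extend it additively. We have $A(U)=A(k(U))=A(U\times\A^1)$, so $M$ is birational and $\A^1$-invariant. Being birational, $M$ takes Nisnevich squares to squares that are both cartesian and cocartesian. It is therefore a sheaf without higher cohomology, and so it defines an object of $\cS$.

The identity of $A$ is not divisible by $3$, so it gives a nonzero element of $M(A)$. This element pulls back to zero along multiplication by $3$. It thus defines a nonzero class in $\tilde H^0(C;M)$. Since $2M=0$, the class extends to a nonzero class in $\tilde H^m(\cY;M)$. Hence $\Sigma^\infty_{S^1}\cY\ne0$.
\end{proof}

\begin{thebibliography}{EHKSY}

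\bibitem[ABH]{ABH} A.~Asok, T.~Bachmann and M.~J.~Hopkins, \emph{On $\P^1$-stabilization in unstable motivic homotopy theory}, arXiv:2306.04631.

\bibitem[AGP]{AGP} A.~Ananyevskiy, G.~Garkusha and I.~Panin, \emph{Cancellation theorem for framed motives of algebraic varieties}, Adv. Math. \textbf{383} (2021).

\bibitem[Ayo14]{Ayo} J.~Ayoub, \emph{L'alg\`ebre de Hopf et les groupes de Galois motiviques d'un corps de caract\'eristique nulle, I}, J. Reine Angew. Math. \textbf{693} (2014), 1--149.

\bibitem[Bac18]{Bac18} T.~Bachmann, \emph{On the conservativity of the functor assigning to a motivic spectrum its motive}, Duke Math. J. \textbf{167} (2018), 1525--1571.

\bibitem[Bac20]{Bac23} T.~Bachmann, \emph{The zeroth $\P^1$-stable homotopy sheaf of a motivic space}, arXiv:2003.12021.

\bibitem[Bac21]{Bac21} T.~Bachmann, \emph{Rigidity in \'etale motivic stable homotopy theory}, Algebr. Geom. Topol. \textbf{21} (2021); arXiv:1810.08028.

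\bibitem[BE\O]{BEO} T.~Bachmann, E.~Elmanto and P.~A.~\O stv\ae r, \emph{Stable motivic invariants are eventually \'etale local}, arXiv:2003.04006.

\bibitem[BH21]{BH} T.~Bachmann and M.~Hoyois, \emph{Remarks on \'etale motivic stable homotopy theory}, arXiv:2104.06002.

\bibitem[BO74]{BO} S.~Bloch and A.~Ogus, \emph{Gersten's conjecture and the homology of schemes}, Ann. Sci. \'Ecole Norm. Sup. \textbf{7} (1974), 181--201.

\bibitem[BY20]{BY} T.~Bachmann and M.~Yakerson, \emph{Towards conservativity of $\Gm$-stabilization}, Geom. Topol. \textbf{24} (2020); arXiv:1811.01541.

\bibitem[EHKSY]{EHKSY} E.~Elmanto, M.~Hoyois, A.~A.~Khan, V.~Sosnilo and M.~Yakerson, \emph{Modules over algebraic cobordism}, Forum Math. Pi \textbf{8} (2020); arXiv:1908.02162.

\bibitem[Fel21]{Fel} N.~Feld, \emph{MW-homotopy sheaves and Morel generalized transfers}, Adv. Math. \textbf{393} (2021); arXiv:2007.15069.

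\bibitem[Hoy15]{Hoy} M.~Hoyois, \emph{From algebraic cobordism to motivic cohomology}, J. Reine Angew. Math. \textbf{702} (2015), 173--226.

\bibitem[KS17]{KS} B.~Kahn and R.~Sujatha, \emph{Birational motives, II: triangulated birational motives}, Int. Math. Res. Not. (2017), 6778--6831.

\bibitem[Lev08]{Lev08} M.~Levine, \emph{The homotopy coniveau tower}, J. Topol. \textbf{1} (2008), 217--267.

\bibitem[Lev10]{Lev10} M.~Levine, \emph{Slices and transfers}, Doc. Math., Extra Vol. (2010), 393--443.

\bibitem[Lev13]{Lev13} M.~Levine, \emph{Convergence of Voevodsky's slice tower}, Doc. Math. \textbf{18} (2013); arXiv:1201.0279.

\bibitem[Lev14]{Lev14} M.~Levine, \emph{A comparison of motivic and classical stable homotopy theories}, J. Topol. \textbf{7} (2014), 327--362.

\bibitem[Mor05]{Mor05} F.~Morel, \emph{The stable $\A^1$-connectivity theorems}, $K$-Theory \textbf{35} (2005), 1--68.

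\bibitem[Mor12]{Mor12} F.~Morel, \emph{$\A^1$-algebraic topology over a field}, Lecture Notes in Math. 2052, Springer, 2012.

\bibitem[MVW]{MVW} C.~Mazza, V.~Voevodsky and C.~Weibel, \emph{Lecture notes on motivic cohomology}, Clay Math. Monogr. 2, 2006.

\bibitem[R\O08]{RO} O.~R\"ondigs and P.~A.~\O stv\ae r, \emph{Modules over motivic cohomology}, Adv. Math. \textbf{219} (2008), 689--727.

\bibitem[Spi10]{Spi} M.~Spitzweck, \emph{Relations between slices and quotients of the algebraic cobordism spectrum}, Homology Homotopy Appl. \textbf{12} (2010), 335--351.

\bibitem[Sus00]{Sus} A.~Suslin, \emph{Higher Chow groups and \'etale cohomology}, in: Cycles, transfers, and motivic homology theories, Ann. of Math. Stud. 143, 2000.

\bibitem[Voe04]{Voe04} V.~Voevodsky, \emph{On the zero slice of the sphere spectrum}, Proc. Steklov Inst. Math. \textbf{246} (2004), 93--102.

\bibitem[Voe10]{Voe10} V.~Voevodsky, \emph{Cancellation theorem}, Doc. Math., Extra Vol. (2010), 671--685.

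\bibitem[Voe11]{Voe11} V.~Voevodsky, \emph{On motivic cohomology with $\Z/l$-coefficients}, Ann. of Math. \textbf{174} (2011), 401--438.

\end{thebibliography}
\end{document}
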